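# Collective exploration of arbitrary graphs is O(log² k)-competitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm with which $k$ robots explore any unknown graph with $n$ vertices and depth $D$ in $O(\frac nk\log k+D\log^2k)$ rounds. Its competitive ratio is $O(\log^2k)$. No $o(k)$-competitive algorithm was previously known for general graphs, and the new ratio matches the best one known for trees.

## 1. Introduction

Kao, Ma, Sipser and Yin [1] studied several robots searching disjoint paths. They closed by asking about parallel exploration time, and about searching layered graphs, where robots can take shortcuts. The general question behind both is how much a team of robots can speed up the exploration of an unknown environment.

We use the standard model of [7]. A team of $k\ge2$ robots starts at a vertex $r$ of an unknown finite, connected, simple graph $G=(V,E)$. There are $n$ vertices, and $D$ is the largest distance from $r$. In each round every robot may cross one edge. Visiting a vertex reveals the identifiers of its neighbours. Communication and computation are unrestricted. The goal is to visit every vertex. Even with a map this takes at least $\max\{(n-1)/k,D\}$ rounds.

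**Previous results.** For trees, the competitive ratio $O(k/\log k)$ of Fraigniaud, Gąsieniec, Kowalski and Pelc [2] was improved in [4] and then to $O(\sqrt k)$ in [5]. In September 2026, Cosson and Massoulié [6] obtained $2n/k+O(D\log^2k)$ rounds. The best lower bound on the ratio is $\Omega(\log k/\log\log k)$ [3].

For general graphs, $O(D)$ rounds suffice with $k=Dn^{1+\epsilon}$ robots [7]. Further results, mostly for special graph classes, appear in [8, 9, 10]. As a function of $k$, the best ratio was the trivial $O(k)$ of a single depth-first search. Whether $o(k)$ is possible is stated as open in [6].

**New results.**

**Theorem 1.** There is a deterministic online algorithm with which $k$ robots explore every graph in
$$O\Big(\frac nk\log k+D\log^2k\Big)$$
rounds, without knowing $n$ or $D$. In particular, it is $O(\log^2k)$-competitive.

**Corollary 2.** Suppose a robot sees only the identifier and ports of its current vertex, and the port by which it entered. Then all $m$ edges can be traversed in $O(\frac mk\log k+D\log^2k)$ rounds. This is again $O(\log^2k)$-competitive.

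*Proof.* Run Theorem 1 on the graph obtained by subdividing every edge twice, naming each new vertex by an endpoint and a port. A robot simulated at a new vertex stands at that endpoint. It learns the name of the other neighbour by crossing the edge and returning. Each simulated round takes $O(1)$ rounds. The subdivided graph has $n+2m$ vertices and depth at most $3D+1$. ∎

**Method and credit.** Section 2 puts a nonlinear harmonic measure on the unexplored vertices and proves that it moves little, whatever the order of exploration. Sections 3 and 4 show how to ensure that either many robots work or this measure moves.

On trees, the measure is the minimizer of the power regularizer of [6], where it is also linearized as an electrical network. For graphs with cycles we use test functions of Caccioppoli and Hardy type from elliptic theory, and a flatness estimate modelled on Jones's travelling salesman theorem [11]. The algorithm borrows the idea of work stealing, local radii as in [12], the forest rounding of [13], and a transport potential as in [14]. The proofs are self-contained.

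Throughout, $\lesssim$ hides absolute constants, $d$ is distance in $G$, and $B(v,y)$ is the set of vertices within distance $y$ of $v$.

## 2. A stable measure on the frontier

### 2.1 Definition and statement

Regard each edge as a unit interval with an arbitrary orientation, and extend functions on vertices linearly. We write $f'$ for the derivative along edges and $\int$ for the sum of the integrals over edges. Products and compositions are formed pointwise on edges, so the chain rule holds.

Fix an odd integer $q$ larger than a suitable absolute constant. For nonempty $S\subseteq V$, let $h=h_S\ge0$ be the unique maximizer of
$$\mathcal J(f)=f(r)-\frac1{q+1}\int (f')^{q+1}$$
among functions vanishing on $S$. Optimality gives numbers $\mu_S(w)$ such that, for every Lipschitz $\varphi$,
$$\int (h')^q\varphi'=\varphi(r)-\sum_{w\in S}\mu_S(w)\varphi(w).$$

Thus the downhill flow of size $|h'|^q$ carries one unit from $r$ to $S$, and $\mu_S$ is its exit distribution. If $r\notin S$, then $\mu_S(w)=\sum_{x\sim w}h(x)^q$. The flow is acyclic, so
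$$|h'|\le1,\qquad h(x)\le d(x,S).$$
Both $h_S$ and $\mu_S$ depend only on edges with an endpoint outside $S$.

We use the usual comparison principle: solutions with ordered boundary values are ordered. To prove it, subtract the two equations and test with the positive part of the difference of the solutions.

Let $v_1=r,v_2,\dots,v_s$, with $s<n$, be distinct vertices, each after the first adjacent to an earlier one. Put $S_i=V\setminus\{v_1,\dots,v_i\}$, $h_i=h_{S_i}$ and $\mu_i=\mu_{S_i}$. Let $H_i$ consist of the edges incident to $v_1,\dots,v_i$. By comparison, $\mu_i\ge\mu_{i-1}$ on $S_i$. Define
$$\mathrm{cost}_i=\sum_{w\in S_i}\big(\mu_i(w)-\mu_{i-1}(w)\big)\,d_{H_i}(v_i,w),\qquad \delta_i=d(v_i,S_i).$$
Only vertices of $H_i$ contribute to the sum.

**Theorem 3.** For every such sequence,
$$\sum_i\mathrm{cost}_i\lesssim q^2\Big(D+2^{-q}\big(n+\textstyle\sum_i\delta_i\big)\Big).$$

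We charge the cost to the increments $\Delta_i=h_i(r)-h_{i-1}(r)\ge0$, whose sum is at most $D$.

### 2.2 Where the increments occur

**Lemma 4.** For every vertex $z$ and every $y>0$,
$$\sum\{\Delta_i: v_i\in B(z,y),\ \delta_i\le y\}\le6y.$$

*Proof.* For $C\subsetneq V$, let $F(C)$ be the maximum of $\mathcal J$ over functions supported in $C$. Then $F(C)=\frac q{q+1}h_{V\setminus C}(r)$. Convexity on each edge gives
$$\mathcal J(\max(f,g))+\mathcal J(\min(f,g))\ge\mathcal J(f)+\mathcal J(g).$$
Hence $F$ is supermodular: adding a vertex to a larger set gains at least as much as adding it to a smaller one.

Let $A$ be the set of vertices in the sum, let $v_j$ be the last of them, and put $C=\{v_1,\dots,v_j\}$. Supermodularity bounds the sum by $\frac{q+1}q(F(C)-F(C\setminus A))$. On $A$ we have $h_j\le2y+\delta_j\le3y$. So $(h_j-3y)_+$ is supported in $C\setminus A$, and it shows that $F(C\setminus A)\ge F(C)-3y$. ∎

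The *depth* of a vertex is its distance from $r$. Ancestors are taken in a fixed breadth-first tree of $G$. A *scale* for step $i$ is a power of two $y\ge\delta_i$. Define
$$\omega_i(y)=\max\big(\{\delta_i\}\cup\{d(x,x'):x,x'\in B(v_i,y)\text{ have equal depth}\}\big).$$
With $y$ ranging over scales, put
$$\Theta_i=\max_y\frac{|B(v_i,y)|}y,\qquad W_i=\sum_y\Big(\frac{\omega_i(y)}y\Big)^2,\qquad N_i=\max\{2^q,\Theta_i,W_i\}.$$

**Lemma 5.** For $\lambda\ge2^q$, we have $\sum\{\Delta_i:N_i>\lambda\}\lesssim n/\lambda$.

*Proof.* For each $i$ with $\Theta_i>\lambda$, choose a ball $B(v_i,y_i)$ witnessing this. Select disjoint balls greedily by decreasing radius. Their radii sum to at most $n/\lambda$. Every such $v_i$ lies in $B(v_j,2y_j)$ for a selected $j$ with $y_j\ge\delta_i$. By Lemma 4, these indices contribute at most $12n/\lambda$.

It remains to prove $\sum_i\Delta_iW_i\lesssim n$ and apply Markov's inequality. The terms with $\omega_i(y)=\delta_i$ contribute $O(D)$.

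For the other terms, order the vertices of each depth by repeatedly taking one farthest from those already taken. Let $\kappa(z)$ be the distance from $z$ to its predecessors, with $\kappa=\infty$ for the first vertex.

Suppose two vertices of equal depth are at distance $e>0$. Each is at distance less than $e/3$ from a vertex of that depth with $\kappa\ge e/3$. These two nearby vertices are distinct, and the later one has $\kappa\in[e/3,5e/3]$.

Now let $\omega=\omega_i(y)=d(x,x')\le2y$. For each integer $0\le j\le\omega/4$, the $j$-th ancestors of $x$ and $x'$ are at distance between $\omega/2$ and $3\omega/2$. We therefore obtain at least $\omega/4$ distinct vertices $z\in B(v_i,3y)$ with $\omega/6\le\kappa(z)\le5y$. Consequently
$$\omega^2\le24\sum\{\kappa(z):z\in B(v_i,3y),\ \kappa(z)\le5y\}.$$
Multiply by $\Delta_i/y^2$ and sum. By Lemma 4 the result is
$$\lesssim\sum_{z:\,\kappa(z)<\infty}\kappa(z)\sum_{y\ge\kappa(z)/5}\frac{y}{y^2}\lesssim n.\qquad∎$$

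### 2.3 Linearizing one step

Fix $i$ and drop it from $v,S,H,\delta,\Delta,\omega,N$. For $0\le t\le h_i(v)$, let $h$ maximize $\mathcal J$ subject to $h=0$ on $S$ and $h(v)=t$. This interpolates between $h_{i-1}$ and $h_i$ over a range of $t$ of length at most $\delta$.

By comparison, each value of $h$ is nondecreasing and 1-Lipschitz in $t$. The masses $\mu(w)$ absorbed on $S$ are nondecreasing, and the mass $a$ absorbed at $v$ decreases to zero. In particular $a\ge0$, and still $|h'|\le1$.

For almost every $t$ we may define
$$g=\partial_th\in[0,1],\qquad c=(h')^{q-1}\in[0,1],\qquad b_w=\partial_t\mu(w)/q\ge0,\qquad b=\sum_{w\in S}b_w.$$
Here $g(v)=1$ and $g=0$ on $S$. The equation for $h$ and its derivative are
$$\int c\,h'\varphi'=\varphi(r)-a\varphi(v)-\sum_{w\in S}\mu(w)\varphi(w),\tag{1}$$
$$\int c\,g'\varphi'=b\varphi(v)-\sum_{w\in S}b_w\varphi(w).\tag{2}$$
Since $c=0$ outside $H$, all test functions and integrals below are on $H$. Put $\mathcal E=g(r)$. Then
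$$\Delta=\int\mathcal E\,dt,\qquad \mathrm{cost}_i=q\int\sum_wb_w\,d_H(v,w)\,dt.\tag{3}$$

**Lemma 6.** Let $\psi\ge0$ be Lipschitz with $\psi(v)=0$.

(a) Both $\int c\psi^2g'^2$ and $\sum_wb_w\psi(w)^2$ are at most $4\int c\psi'^2$.

(b) If $u=\psi^2$ satisfies $|u'|\le\sigma/2$, where $0<\sigma\le1$, then
$$\sum_wb_wu(w)\lesssim\mathcal E\log(e/\mathcal E)+\xi,\qquad\text{where }\ \xi=\sigma^{(q-1)/2}\int\psi'^2.$$

*Proof.* (a) Testing (2) with $\psi^2g$ gives $\int c\psi^2g'^2=-2\int cgg'\psi\psi'$. Testing it with $\psi^2$ gives $\sum b_w\psi(w)^2=-2\int cg'\psi\psi'$. Apply Cauchy–Schwarz to each identity in turn.

(b) Let $O=\{u>h\}$. With $0/0=0$, put
$$I=\int\frac{c\,h\,g'^2}g,\qquad P=\int_Oc\,|g'h'|,\qquad Q=\int_O\frac{c\,g\,h'^2}h.$$

*Bounding $I$.* For $\tau>0$, test (2) with $h\log(g+\tau)$ and test (1) with $\int_0^g\log(x+\tau)\,dx$. Subtract and let $\tau\to0$. This gives
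$$I=\mathcal E\log(e/\mathcal E)-a\le\mathcal E\log(e/\mathcal E).$$

*Reducing to $P$.* On $\mathcal T=\{|u'|>|h'|/2\}$ we have $c\le\sigma^{q-1}$. By (a) and Cauchy–Schwarz, $\int_{\mathcal T}c|g'u'|\le4\xi$. Hence
$$\int_Oc|g'u'|\le P/2+4\xi.\tag{4}$$
Testing (2) with $(u-h)_+$ now gives
$$\sum_wb_wu(w)=\int_Oc\,g'(h'-u')\le3P/2+4\xi.$$

*Bounding $Q$.* Let $\beta=\big(\log\frac{u+\tau}{h+\tau}\big)_+$, which vanishes at $v$. Test (1) with $g\beta$ and (2) with $h\beta$, and subtract:
$$\int c\,(gh'-hg')\,\beta'=\mathcal E\beta(r)\ge0.$$
Expanding $\beta'$ and using $h<u$ on $O$ yields
$$Q_\tau:=\int_O\frac{c\,g\,h'^2}{h+\tau}\le\int_O\frac{c\,g\,|h'u'|}{u+\tau}+\int_Oc|g'u'|+P.$$
Outside $\mathcal T$, the first integral on the right contributes at most $Q_\tau/2$. On $\mathcal T$ its integrand is at most $2cu'^2/u=8c\psi'^2$, so it contributes at most $8\xi$. Using (4) and letting $\tau\to0$, we get $Q\le3P+24\xi$.

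Finally, $P\le\sqrt{IQ}\le3I/2+Q/6$. Hence $P\le3I+8\xi$, which proves (b). ∎

To bound the error $\xi$ using vertex counts, we modify the distance from $v$. Call an integer $j\ge0$ *narrow* if at most $8N$ vertices have $d_H(v,\cdot)\in\{j,j+1\}$. For $x\in V(H)$, let $\ell(x)$ be the number of narrow integers below $d_H(v,x)$.

Below any scale $y$, at most $y/4$ integers are not narrow, because $|B(v,y)|\le Ny$. It follows that:

- $\ell$ is 1-Lipschitz on $H$, and $\ell(v)=0$;
- $\ell(x)\ge d_H(v,x)/2$ whenever $d_H(v,x)\ge\delta$;
- at most $16N^2$ edges join any two consecutive levels of $\ell$.

The *shells* $S^y=\{w\in S\cap V(H):y/4<\ell(w)\le y/2\}$, indexed by scales, partition $S\cap V(H)$. Also $S^y\subseteq B(v,y)$.

Applying Lemma 6(b) to all shells would incur an error at every scale, and the number of scales is not bounded in terms of $q$. The next lemma handles all but a few of them.

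### 2.4 Scales at which the graph is nearly a path

Call a scale $y$ *rough* if $\omega(y)>y/N$. Since $W_i\le N$, there are at most $N^3$ rough scales. Call $y$ *marked* if $[y,N^6y]$ contains a rough scale. There are at most $N^4$ marked scales.

**Lemma 7.** Let $y$ be unmarked, and let $y^*$ be the least rough scale above it, or $\infty$ if there is none. For an absolute constant $C$,
$$y\sum_{w\in S^y}b_w\lesssim N^2\Big(\frac{Cq\,\omega(8y)}y\Big)^{q-1}+\frac{N^2y}{y^*}.$$

*Proof.* If $y^*=\infty$, replace it by an arbitrarily large scale. Write $\omega=\omega(8y)$, so that $1\le\delta\le\omega\le8y/N$. Put $\mathcal B=B(v,y^*/4)$ and $p(x)=d(r,x)-d(r,v)$.

*Step 1: small cross-sections.* Let $x\in\mathcal B$ with $e=d(v,x)\ge y$. Replace the deeper of $v,x$ by its ancestor at the depth of the other. The resulting pair lies in $B(v,2e)$, and the scale in $[2e,4e)$ is not rough. Thus $e\le|p(x)|+4e/N$, so $|p(x)|\ge e/2$.

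For $|j|\le4y$, the *section* $\Sigma_j=\{x\in\mathcal B:p(x)=j\}$ therefore lies in $B(v,8y)$. It has diameter at most $\omega$ in $G$, and all its neighbours lie in $\mathcal B$.

*Step 2: a region where $h$ is small.* Let $p_-$ and $p_+$ be the least and greatest $j\in[-3y,3y]$ for which $\Sigma_j$ meets $S\cup\{v\}$. On these two sections $h\le\delta+\omega\le2\omega$. No section strictly between them contains the only source $r$. By the maximum principle, $h\le2\omega$ on those sections too.

Put $j_\pm=p_\pm\pm2\omega$, and let $U$ be the union of the sections from $j_-$ to $j_+$. Then $h\le4\omega$ on $U$. For a vertex deeper than $\Sigma_{p_+}$, this follows by passing to its ancestor in $\Sigma_{p_+}$. A vertex shallower than $\Sigma_{p_-}$ is within $\omega$ of an ancestor of a point of $\Sigma_{p_-}\cap(S\cup\{v\})$, hence within $3\omega$ of that point. Note that $U$ contains $v$ and $S^y$.

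*Step 3: the ends of the region.* If $|j_\pm|\ge y$, then $\ell\ge y/2$ on $\Sigma_{j_\pm}\cap V(H)$. Otherwise, a geodesic between two vertices of this section stays in sections beyond $p_\pm$ with indices in $[-3y,3y]$. It avoids $S$ and so lies in $H$. In that case $\ell$ varies by at most $\omega$ on the section.

Divide $[0,y/4]$ into eight equal intervals. We can choose one, $J$, whose interior avoids $\ell(r)$ and such that the values of $\ell$ on each end section lie entirely on one side of its interior. Indeed, these conditions exclude at most five intervals. Let $J_0$ be the middle half of $J$. Let $\mathcal K$ be the set of edges of $H$ inside $U$ that join consecutive levels in $J_0$. Then $|\mathcal K|\lesssim N^2y$.

*Step 4: $\mathcal K$ has small conductance.* On $U$, let $\zeta$ be the trapezoidal function of $\ell$ that equals 1 on $J_0$ and 0 outside $J$. Put $\zeta=0$ outside $U$. It vanishes at $r$ and on both end sections. Thus $|\zeta'|\lesssim1/y$, and $\zeta'$ is supported on $O(N^2y)$ edges inside $U$.

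Test (1) with $\zeta^{q+1}h$. The right side is nonpositive, so Hölder's inequality gives
$$\|\zeta h'\|_{q+1}\le(q+1)\|h\zeta'\|_{q+1}\lesssim\frac{q\omega}y(N^2y)^{1/(q+1)}.$$
Since $\zeta=1$ on $\mathcal K$, a second application of Hölder's inequality gives
$$\int_{\mathcal K}c\lesssim N^2y\,(Cq\omega/y)^{q-1}.$$

*Step 5: the test function.* On $U$, let $\chi$ be the function of $\ell$ that equals 0 below $J_0$, equals 1 above it, and is linear in between. It is constant on each end section. Extend it by these constants to the corresponding sides of $\mathcal B\setminus U$. If an end section has no vertex of $H$, use 0 on that side.

Let $\chi_1$ be the function of $\ell$ that falls linearly from 1 to 0 between $y^*/32$ and $y^*/16$. It vanishes outside $B(v,y^*/8)$, and $\int\chi_1'^2\lesssim N^2/y^*$.

At vertices, set $\psi=\min(\chi,\chi_1)$ in $\mathcal B$ and $\psi=0$ elsewhere. Then $\psi(v)=0$, $\psi=1$ on $S^y$, and
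$$\int c\psi'^2\lesssim y^{-2}\int_{\mathcal K}c+N^2/y^*.$$
Lemma 6(a) completes the proof. ∎

### 2.5 Proof of Theorem 3

*Unmarked shells.* Here $\omega(8y)/(8y)\le1/N$. Since $q$ is large and $N\ge2^q$, we have $8Cq\le\sqrt N$, and therefore
$$\Big(\frac{Cq\,\omega(8y)}y\Big)^{q-1}\le N^{-4}\Big(\frac{\omega(8y)}{8y}\Big)^2.$$
So the first terms in Lemma 7 sum to at most $N^{-2}W_i\le1/N$. For each rough $y^*$, the second terms sum to $O(N^{-4})$. Thus the unmarked shells contribute $O(1/N)$ to $\sum_wb_w\ell(w)$.

*Marked shells.* Put $\sigma=N^{-16/(q-1)}\ge1/N$ and define, at vertices,
$$\psi=\frac{\sqrt\sigma}2\max_{y\text{ marked}}\frac{\min(\ell,y)}{\sqrt y}.$$
Suppose $\psi$ changes on an edge from level $j$ to level $j+1$. A scale $y$ attaining the maximum at $j+1$ must exceed $j$. On that edge, $\psi\le\sqrt{\sigma y}/2$ and $|\psi'|\le\sqrt{\sigma/y}/2$.

Hence $|(\psi^2)'|\le\sigma/2$ and $\int\psi'^2\lesssim N^2\cdot N^4$. On marked shells, $\psi^2\ge\sigma\ell/16$. By Lemma 6(b), their contribution is
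$$\lesssim\sigma^{-1}\big(\mathcal E\log(e/\mathcal E)+N^{-2}\big)\lesssim qN^{18/q}\mathcal E+1/N.$$
Here we used $\mathcal E\log(e/\mathcal E)\lesssim\mathcal E\log N+N^{-2}$ and $\log N\le qN^{1/q}$.

Since $d_H(v,w)\le2\ell(w)$, equation (3) gives
$$\mathrm{cost}_i\lesssim q^2N_i^{18/q}\Delta_i+q2^{-q}\delta_i.$$
Group the indices with $N_i>2^q$ according to $N_i\in(2^{q+j},2^{q+j+1}]$. For $q\ge36$, Lemma 5 yields
$$\sum_iN_i^{18/q}\Delta_i\lesssim D+\sum_{j\ge0}2^{j/2}\,n2^{-q-j}\lesssim D+2^{-q}n.\qquad∎$$

## 3. The algorithm

We use three absolute constants $16\le\Gamma\ll\Lambda\ll K$. They are powers of two, chosen in this order. The constants hidden by $\lesssim$ will not depend on them. If $k<K$, one robot performs depth-first search. Otherwise put
$$\varepsilon=\Lambda/k,\qquad\eta=K/k.$$
The exponent $q=\Theta(\log k)$ is fixed at the end.

Time is divided into *ticks* of $O(\Lambda)$ rounds. Vertices are *processed* one at a time, each by a robot standing on it. The root is processed at tick 0. The *known graph* consists of the edges incident to processed vertices, and $d_t$ is its metric at the start of tick $t$. Information obtained by merely passing through a vertex is ignored. Known distances never increase.

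### 3.1 Particles, shadows and hubs

Apply Section 2 to the order of processing. Let $X$ be the random position that starts at $r$ and, when its current vertex $v_i$ is processed, jumps to $w$ with probability
$$\big(\mu_i(w)-\mu_{i-1}(w)\big)/\mu_{i-1}(v_i).$$
Its law is always the current $\mu_i$. Its expected total movement is $M=\sum_i\mathrm{cost}_i$.

A *particle* is a possible history of $X$, and *mass* means probability. The algorithm tracks all of the finitely many histories, so it makes no random choices.

Each particle has a *shadow* $Y$, initially at $r$. At the start of each tick, if $Y\ne X$, the shadow moves one edge along a shortest known path towards $X$.

For a known vertex $z$, let $\rho_t(z)$ be the least integer $j\ge0$ such that $\mathbb P(d_t(z,Y_t)\le j)\ge\varepsilon$. Let $R_t(z)$ be the least power of two that is at least $\max(1,\rho_t(z))$. The function $\rho_t$ is 1-Lipschitz, and $\rho_{t+1}(z)\le\rho_t(z)+1$. For every known vertex $z$,
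$$\mathbb P\big(d_t(z,Y_t)<\rho_t(Y_t)/2\big)\le\varepsilon,\tag{5}$$
because this event implies $d_t(z,Y_t)<\rho_t(z)$.

**Lemma 8.** There is an absolute constant $\alpha$ such that one can assign online to each particle a vertex $Z_t$, with $Z_0=r$, satisfying:

1. $d_t(Y_t,Z_t)\le\alpha R_t(Y_t)$;
2. $Z_t$ takes at most $1/\varepsilon$ values at each tick;
3. each particle's $Z$ moves a total distance $\lesssim T$ in the first $T$ ticks.

*Proof.* We maintain *hubs*. Each has a centre, a radius $R$, and a *core*: the particles whose shadows were within $R$ of the centre at its creation. It expires at the next tick divisible by $R$. Until then, its core stays within $2R$ of its centre. Start with a hub of radius 1 at $r$.

At each tick, remove the expired hubs. Then examine the known vertices $x$ in nondecreasing order of $R_t(x)$. Let $\mathcal C$ be the set of particles whose shadows are within $R_t(x)$ of $x$.

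- If $\mathcal C$ meets the core of a hub of radius at most $R_t(x)$, that hub *serves* $x$.
- Otherwise create a hub with centre $x$, radius $R_t(x)$ and core $\mathcal C$. It serves $x$. Destroy all older hubs whose cores meet $\mathcal C$.

Cores are disjoint and have mass at least $\varepsilon$. The hub serving $x$ survives the update, and its centre is within $3R_t(x)$ of $x$.

Each particle is attached to a hub, whose centre is $Z$. If that hub has radius $R$ and expires, attach the particle to the hub serving the old centre. The new radius is at most $2R$. If the hub is destroyed, use the hub that destroyed it, whose radius is at most $R/2$. Either move costs $O(R)$. Afterwards, if property 1 fails, *reset* the particle to the hub serving $Y_t$. This gives properties 1 and 2.

For a fixed particle, let $\Sigma$ be the sum of $R_t(Y_t)$ over its resets. Consider two consecutive expiries with no reset between them, of radii $R'$ and then $R\le2R'$. Their times are distinct multiples of $\min(R,R')$, so they are at least $R/2$ apart. Thus expiries cost $O(T+\Sigma)$ in total. Successive destructions halve the radius, so they also cost $O(T+\Sigma)$.

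Let $e$ be the sum of $d_t(Y,Z)$ just before resets, so $\Sigma\le e/\alpha$. For $\alpha\ge6$, each reset at least halves this distance. The distance grows only through shadow moves, expiries and destructions. Hence $e\lesssim T+e/\alpha$. For large $\alpha$ we get $e\lesssim T$, and resets cost at most $2e$. ∎

### 3.2 Epochs

Each particle divides its time into consecutive *epochs*. At the first tick of an epoch, put $R=R_t(Y_t)$.

- If $Y_t\ne X$ or $R\le\Lambda$, the epoch lasts one tick.
- Otherwise the epoch is *long*. It has *size* $L=R/\Gamma$ and lasts $2L$ ticks.

During the first $L$ ticks of a long epoch, until $X$ is processed, the particle is *active*. Its *anchor* is the first processed neighbour of $X$.

The active particles with a given anchor have mass less than $\varepsilon$. To see this, consider the latest start of their epochs. At that tick all their shadows were within distance 2 of a shadow with $\rho>\Lambda$.

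### 3.3 Stacks and orders

A *stack* is a path of processed vertices with a bottom and a top. A robot, its *owner*, stands at the top. Stacks are disjoint. Initially there is one stack, $(r)$.

In a *work step*, if the top has an unprocessed neighbour, the owner moves there, processes it and pushes it. Otherwise the owner pops the top and moves to the new top, if there is one. Simultaneous choices are resolved in a fixed order.

Every vertex is pushed once and popped once, so there are at most $2n$ work steps in total. The anchor of an active particle is always on a stack.

An *order* sends a robot to a *target*. It has a duration, counted from its tick of issue inclusive, and is executed in its last tick. There are two kinds.

- A *visit* has duration 1. The robot processes the target and owns the new one-vertex stack.
- A *cut* targets the anchor $x$ of an active particle of size $L$. It has duration $R/\Lambda=\Gamma L/\Lambda\le L/4$. If at execution $x$ is on a stack and is not its top, the stack is cut just above $x$, and the robot owns the lower part. Otherwise nothing happens.

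A robot's *job* starts with its order. It ends when its stack becomes empty, or at execution if it obtains no stack. The robot then rests in place for as many ticks as the job lasted. It is *busy* during the job and the rest, and *free* otherwise. The first owner is regarded as having had a visit order to $r$.

A pending cut marks the stack link just above its target, if there is one. The mark disappears when that link is cut or popped. Marks made by Rule 2 below are called *fences*. Splitting the stacks at their fences gives the *segments*.

For an active particle, let $A^-$ and $A^+$ be the numbers of vertices below and above its anchor in its segment. Segments never merge. Hence $A^-$ never increases, and $A^+$ increases by at most one per tick.

### 3.4 One tick

1. **Update** shadows, hubs and epochs.
2. **Return.** Give each robot mass $1/k$. Compute a minimum-cost transport plan in $d_t$ from the robots to the law of $Z_t$. Choose a basic solution, whose support is a forest. Each free robot assigned entirely to one vertex moves towards it, stopping on arrival or after $\Lambda$ edges. Those that arrive are *idle*.
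3. **Dispatch.** Apply the rules below until none applies.
4. **Travel.** Robots with orders move up to $3\alpha\Lambda$ edges towards their targets. Execute the orders that are due.
5. **Work.** Every owner makes one work step.

A particle is *attended* while an idle robot stands at its $Z_t$. Each rule selects an attended particle and gives the order to such a robot, which stops being idle. By Lemma 8 the robot arrives in time, since an active particle has $R_t(Y_t)\le2R$.

**Rule 1.** If an attended particle has $Y_t=X$ and $R_t(Y_t)\le\Lambda$, order a visit to $X$, unless one is already ordered.

**Rule 2.** If an attended active particle has $A^-,A^+\ge2kL$, order a cut at its anchor.

**Rule 3.** For each size $L$, split the segments further at the marks of pending Rule 3 orders of that size. Call the parts *$L$-pieces*. If the attended active particles of size $L$ anchored in one $L$-piece have mass at least $3\eta$, order a cut at one of their anchors that leaves mass at least $\eta$ of them in each part. This is possible because each anchor carries mass less than $\varepsilon\le\eta$.

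**Rule 4.** Fix a segment, a side $s\in\{-,+\}$ and a power of two $\theta\in[1,2k]$. Consider the attended, active, unreserved particles anchored there with $\theta\le A^s/L<2\theta$. If their mass is at least $\eta$, order a cut for one with the least $A^s$. *Reserve* all these particles until that order is executed.

Rule 3 limits the mass of any one size in a segment. Rules 2 and 4 will ensure that only $O(\log k)$ sizes matter in each segment.

## 4. Analysis

Suppose some vertex is still unprocessed after $T$ ticks. We bound $T$. "Time $t$" means the end of dispatch in tick $t$. The *mass-time* of a property is the sum, over $t\le T$, of the mass of particles having it at time $t$.

Let $B$ be the total number of busy robot-ticks up to $T$. Let $U$ be the mass-time of being unattended.

### 4.1 Resource bounds

**Lemma 9.**

(a) The number of segments, summed over time, is $\lesssim n$.

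(b) Rule 3 orders have total duration $\lesssim\Gamma T/(\Lambda\eta)$.

(c) $B\lesssim n+T/\eta$.

(d) $U\lesssim T/\Lambda+B/k$.

*Proof.* (a) For this argument, continue after tick $T$ without new orders until all stacks are empty. Let $\Sigma$ be the number of segments summed over this extended run.

A fence of size $L$ splits a segment into two parts with at least $2kL$ vertices each. At most $k$ vertices are popped per tick, so both parts have surviving vertices at $2L$ consecutive times. In the genealogy of segments, the number of splits with survivors on both sides is at most the number of current segments. Summing over fences $f$ gives $\Sigma\ge2\sum_fL_f$.

Every stack causes a work step in every tick, and a fence lasts at most $L_f$ ticks. So $\Sigma\le2n+\sum_fL_f$. Hence $\sum_fL_f\le2n$ and $\Sigma\le4n$.

(b) For a fixed size $L$, consider the potential
$$\sum_{L\text{-pieces}}\big(\text{active mass of size }L\text{ in the piece}-\eta\big)_+.$$
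Pieces never merge. The potential therefore increases only when epochs of size $L$ begin, and by at most their mass. Each Rule 3 order of size $L$ decreases it by $\eta$ and lasts $\Gamma L/\Lambda$ ticks.

Since $\rho_t(Y_t)\le2t$, a long epoch begun by tick $T$ lasts at most $8T/\Gamma$ ticks. So the epochs begun by any particle have total length at most $2T$. Summing over $L$ proves (b).

(c) Visits, Rule 2 orders and work steps take $O(n)$ robot-ticks. Rule 3 is covered by (b). Pending Rule 4 orders reserve disjoint sets of mass at least $\eta$, so at most $1/\eta$ are pending at once. Resting at most doubles the total.

(d) The optimal transport cost starts at zero. By Lemma 8, movement of $Z$ increases it by $O(T)$ in total. Busy robots increase it by $O(\Lambda B/k)$. Each free robot that is assigned to a single vertex and fails to arrive decreases it by $\Lambda/k$. This therefore happens $\lesssim kT/\Lambda+B$ times.

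The support is a forest, so at most $1/\varepsilon=k/\Lambda$ robots are assigned to more than one vertex at any tick. Finally, all unattended mass is matched with robots that are not idle. ∎

### 4.2 Record sizes

Fix a segment at time $t$ and a side. Follow the segment backwards through its unique ancestors. Let $\lambda_j$ be the number of vertices this lineage lost on that side between times $j-1$ and $j$, through pops, cuts or fences. Put $\lambda_j=0$ before the lineage began. Define
$$m_t(u)=\max_{1\le j\le u}\frac{\lambda_{t-j+1}+\dots+\lambda_t}j.$$

A size $L$ is a *record* of the segment if, for some side and some power of two $\theta\in[1,k]$,
$$m_t(L/4)\le\theta<m_t(L).$$
Since $m_t$ is nondecreasing, each side and threshold gives at most two records. So a segment has $O(\log k)$ records.

After dispatch, Rule 3 does not apply. By Lemma 9(a,b), the mass-time of attended active particles whose size is a record of their segment is therefore
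$$\lesssim\eta n\log k+\Gamma T/\Lambda.\tag{6}$$

Classify the long epochs completed by tick $T$ as follows. An epoch is:

- *collapsing* if $\rho_t(Y_t)<R/4$ at some tick in it;
- *interrupted* if it is not collapsing and $X$ is processed in its first $L$ ticks;
- *quiet* otherwise.

One of the first $L$ times of a quiet epoch is *exceptional* if the particle is unattended, is unreserved, or has $\min(A^-,A^+)<L$. A quiet epoch is *regular* if it has at most $L/16$ exceptional times.

**Lemma 10.** If $\Lambda/\Gamma$ is large enough, every regular epoch has at least $L/8$ times at which the particle is attended and active and $L$ is a record of its segment.

*Proof.* Number the ticks of the epoch from 1. The particle is reserved at $3L/16$ or more of the first $L/4$ times.

Consider a reservation with parameters $s,\theta$. Let $L'$ and $A'$ be the size and the value of $A^s$ of the target particle. Then
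$$\theta L'\le A'\le A^s<2\theta L.$$
Sizes are powers of two, so $L'\le L$. The duration $\tau=\Gamma L'/\Lambda$ is thus at most $L/4$. In particular, reservations never carry over between epochs, and those begun by time $L/4$ end before time $L/2$. Among these, the reservations for one side $s$ have total duration at least $L/16$. Fix this side.

None of these orders targets our particle's own anchor. Otherwise that anchor would be a top at execution, and $A^+<L$ would hold at all later active times, contradicting regularity.

Consequently, each such order leaves $A^s$ smaller by at least $A'-\tau\ge A'/2$ at execution than at issue. This also holds if the target has already been popped or separated from the anchor. The term $\tau$ allows for pushes.

Put $a=A^s+L$. At issue, $a\le3\theta L$. So the order decreases $\log a$ by at least
$$\frac{A'}{2a}\ge\frac{L'}{6L}=\frac{\Lambda\tau}{6\Gamma L}.$$
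At other times, $\log a$ increases by at most $1/L$ per tick. Let $a_0\le6kL$ be the value of $a$ at the first of these reservations, and let $a_1\ge L$ be its value at time $L/2$. Then
$$\log(a_0/a_1)\ge\frac\Lambda{96\Gamma}-1,$$
so $a_0\ge1000a_1$ when $\Lambda/\Gamma$ is large.

The lineage thus loses at least $999a_1$ vertices on side $s$ between times 0 and $L/2$. It loses at most $a_1$ between times $L/2$ and $L$, because the anchor survives.

Choose a power of two $\theta'\in[16a_1/L,32a_1/L)$. It lies in $[1,k]$. For every $t\in(3L/4,L]$ we have $m_t(L)>\theta'$.

If also $m_t(L/4)>\theta'$, then $t$ ends an interval inside $(L/2,L]$ on which the average loss exceeds $\theta'$. Choosing such intervals greedily from the right gives disjoint intervals covering all these $t$. Their total length is at most $a_1/\theta'\le L/16$.

Discard these times and the exceptional times. At least $L/8$ times in $(3L/4,L]$ remain, and they have the required properties. ∎

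### 4.3 Proof of Theorem 1

Every particle spends its $T$ ticks in epochs. We bound the expected time spent in each kind.

**One-tick epochs.** The mass-time with $Y\ne X$ is at most $M$, because each shadow move reduces its distance to $X$ by one. If $Y=X$ in a one-tick epoch and the particle is attended after dispatch, Rule 1 ensures that $X$ is processed in that tick. The particle then jumps a distance of at least one. These epochs contribute at most $2M+U$.

**Unfinished and collapsing epochs.** An unfinished epoch has length at most $8T/\Gamma$. The quantity $\rho_t(Y_t)$ starts at zero and increases by at most two per tick, so its total decrease is at most $2T$. In a collapsing epoch, whose length is $2R/\Gamma$, it decreases by at least $R/4$. Together these epochs contribute $\lesssim T/\Gamma$.

**Interrupted epochs.** Suppose $X$ is processed in tick $t$, which is the $\tau$-th tick of the processing robot's job. When that job was ordered, its target had $\rho\le2\Lambda\tau$. Since reaching the target, the robot has moved at most one edge per tick. The epoch is not collapsing, so
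$$R/4\le\rho_{t+1}(Y_{t+1})\le2\Lambda\tau+2\tau+1\le4\Lambda\tau.$$

Put $j=\lceil R/(16\Lambda)\rceil\le\tau$. The next $j$ ticks belong to the epoch. The robot is busy during all of them, because its job is followed by a rest of at least $\tau$ ticks. At the start of each, its distance from the shadow is at most $2j<R/8\le\rho(Y)/2$.

By (5), the mass-time of being this close to a busy robot is at most $\varepsilon B$. The epoch has length $\lesssim\Lambda j$. Hence interrupted epochs contribute $\lesssim\Lambda\varepsilon B=\Lambda^2B/k$.

**Quiet epochs that are not regular.** These contribute at most 32 times the mass-time of exceptional times. There are three cases.

- Unattended particles account for at most $U$.
- If $\min(A^-,A^+)<L$, the shadow is within $L<\rho(Y)/2$ of an end of its segment. By (5), such particles have mass at most $2\varepsilon$ per segment.
- The remaining particles are attended and unreserved. Since Rule 2 does not apply, they satisfy $L\le\min(A^-,A^+)<2kL$. Since Rule 4 does not apply, their mass is $\lesssim\eta\log k$ per segment.

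By Lemma 9(a), these epochs contribute $\lesssim U+\eta n\log k$.

**Regular epochs.** By Lemma 10 and (6), these contribute $\lesssim\eta n\log k+\Gamma T/\Lambda$.

Add the five bounds and use Lemma 9(c,d). For a constant $C$ independent of $\Gamma,\Lambda,K$,
$$T\le C\Big[M+(\Lambda^2+K)\frac{n\log k}k+\Big(\frac1\Gamma+\frac\Gamma\Lambda+\frac{\Lambda^2}K\Big)T\Big].$$
Choose $\Gamma$, then $\Lambda$, then $K$, so that the coefficient of $T$ on the right is at most $1/2$. This gives
$$T=O\Big(M+\frac nk\log k\Big).\tag{7}$$

It remains to bound $M$. Suppose a robot processes $v_i$ and next processes $v_j$. Then $\delta_i\le d(v_i,v_j)$, which is at most the distance it walks in between. For the last vertex processed by each robot, $\delta_i\le2D$. Thus $\sum_i\delta_i=O(kT+kD)$, and Theorem 3 gives
$$M=O\big(q^2D+q^22^{-q}(n+kT+kD)\big).$$

The constants here and in (7) do not depend on $q$. Take $q$ to be the least odd integer above $C'\log k$, for a sufficiently large absolute constant $C'$. The term containing $T$ is then absorbed into the left side of (7), leaving
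$$T=O\Big(\frac nk\log k+D\log^2k\Big).$$
This holds for every $T$ at which exploration is unfinished, and each tick takes a constant number of rounds. Theorem 1 follows. ∎

The optimal deterministic competitive ratio for arbitrary graphs therefore lies between $\Omega(\log k/\log\log k)$ and $O(\log^2k)$, the same range as is currently known for trees.
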